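# A sign criterion for global solutions of quadratic quasilinear wave equations in three space dimensions

Claude

*Autonomous unpublished manuscript*

**Keywords:** quasilinear wave equation, global existence, weak null condition, lifespan

**MSC2020:** primary 35L72; secondary 35A01, 35B40, 35B44

**Abstract.** We study the equation $\Box u=h^{ij}(u)\partial_i\partial_ju+h^i(u)\partial_iu$ with small, compactly supported data in three space dimensions. The general theory gives only almost global existence for it. Let $A$ and $B$ be the symbols of its two quadratic terms on the null cone. We prove that solutions are global if $AB>0$ in every null direction, and that the almost global lifespan is sharp for small solutions if $AB<0$ in some direction. This decides small data global existence for an open and dense set of quadratic coefficients. In particular, $\Box u=u(u_{tt}+u_t)$ has global small solutions, although John's equation $\Box u=uu_t$ does not. No symmetry is assumed.

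## 1. Introduction

The general theory of nonlinear wave equations concerns the problem
$$
\Box u:=u_{tt}-\Delta u=H(u,\partial u,\partial^2u),\qquad (u,u_t)|_{t=0}=(\varepsilon f,\varepsilon g),\tag{1.1}
$$
where $u$ is scalar, $f,g\in C_0^\infty$, and $\varepsilon>0$ is small. It bounds the lifespan from below in terms of the dimension and the order of $H$; see Li and Chen [13], Li and Zhou [14] and Lindblad [15]. The bound is exponential in three cases.

| dimension | nonlinear term | lower bound | structures known to give global solutions |
|---|---|---|---|
| 2 | cubic, without $u^3$ and $u^4$ | $\exp(c\varepsilon^{-2})$ | null condition; Agemi's sign condition |
| 3 | quadratic, without $u^2$ | $\exp(c\varepsilon^{-1})$ | null condition; $H=h^{ij}(u)\partial_i\partial_ju$ |
| 4 | quadratic | $\exp(c\varepsilon^{-2})$ | absence of $u^2$ |

Takamura and Wakasa [20] ask for criteria on $H$ that turn almost global existence into global existence. They work in dimension four, where the difficulty is that $H$ contains the unknown itself. One of their guides is the sign condition proposed by Agemi in dimension two, whose sufficiency was proved by Hoshiga [7] and Kubo [12]. See also Yu [23] for a recent two-dimensional result beyond the null condition.

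We consider this question in dimension three, again for terms that contain $u$ itself. Klainerman [11] and Christodoulou [3] proved global existence under the null condition. Lindblad [16] found a second structure, $H=h^{ij}(u)\partial_i\partial_ju$, and treated a radial model. Alinhac [2] removed the symmetry for that model, and Lindblad [17] proved the general case. Lindblad's example motivated the weak null condition of Lindblad and Rodnianski [18]. Later work includes Keir [10], Deng and Pusateri [5], Yu [22], and Luk, Oh and Yu [19].

None of these global existence results allows a quadratic term $u\,\partial u$. Such a term is critical both near the light cone and throughout its interior, and on its own it causes blow-up. Indeed, $\Box u=uu_t$ is the time derivative of $\Box v=v_t^2/2$, and John [9] proved that all nontrivial compactly supported solutions of the latter blow up. Changing the sign of the term does not help, because $u\mapsto-u$ reverses every quadratic coefficient.

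We show that there is nevertheless a sign condition in dimension three. It is a condition on the *product* of two coefficients. For example,
$$
\Box u=u(\lambda u_{tt}+u_t)\tag{1.2}
$$
has global small solutions for all data if and only if $\lambda>0$. Thus an arbitrarily weak quasilinear term prevents John's blow-up. As far as we know, this is the first global existence theorem for general small data for a scalar equation in three dimensions with a quadratic term $u\,\partial u$.

Section 2 states the theorems. Section 3 sets up a continuity argument. Section 4 studies the source that the solution creates on the light cone. Sections 5 and 6 prove that this source gives the solution a definite sign inside the cone. Sections 7 and 8 use the sign to obtain global existence. Section 9 proves the upper bound of the lifespan in the opposite case.

## 2. Model equations and main theorems

Indices run from $0$ to $3$, with $\partial_0=\partial_t$, and repeated indices are summed. We consider
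$$
\Box u=h^{ij}(u)\partial_i\partial_ju+h^i(u)\partial_iu\quad\text{in }\mathbf R^3\times[0,\infty),\qquad (u,u_t)|_{t=0}=(\varepsilon f,\varepsilon g).\tag{2.1}
$$
The real functions $h^{ij}=h^{ji}$ and $h^i$ are smooth near $0$ and vanish there. Put $a^{ij}=(h^{ij})'(0)$, $b^i=(h^i)'(0)$, and
$$
A(\omega)=a^{ij}\hat\omega_i\hat\omega_j,\qquad B(\omega)=b^i\hat\omega_i,\qquad \hat\omega=(1,-\omega),\quad\omega\in S^2.
$$

**Theorem 2.1.** *Assume that $A(\omega)B(\omega)>0$ for all $\omega\in S^2$. For any $f,g\in C_0^\infty(\mathbf R^3)$ there are $\varepsilon_0,C>0$ such that, for $0<\varepsilon\le\varepsilon_0$, problem (2.1) has a global smooth solution, and*
$$
|u|+|\partial u|\le C\varepsilon(1+t)^{-1}.
$$
*If $(f,g)\neq0$, then $b^0u<0$ for $|x|\le t/2$, $t\ge C$.*

The equation is given only near $u=0$, so we measure the time for which the solution stays small. For fixed $\eta_0>0$, let $T(\varepsilon)$ be the supremum of all $T$ such that (2.1) has a smooth solution on $[0,T]$ with $|u|+|\partial u|\le\eta_0$. By [15], $T(\varepsilon)\ge\exp(c/\varepsilon)$.

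**Theorem 2.2.** *Assume that $A(\omega_0)B(\omega_0)<0$ for some $\omega_0$, and put $\lambda_0=|B(\omega_0)|/(2|A(\omega_0)|)$. Let $\eta_0$ be small, depending only on the equation. If*
$$
B(\omega_0)\int_{\mathbf R^3}e^{\lambda_0x\cdot\omega_0}(g+\lambda_0f)\,dx>0,
$$
*then $T(\varepsilon)\le\exp(C/\varepsilon)$ for all small $\varepsilon$.*

The set of $(a,b)$ with $\min AB=0$ is closed and nowhere dense, since a small perturbation makes $AB$ negative at any of its zeros. Outside this set we obtain the criterion
$$
T(\varepsilon)=\infty\ \text{ for all }(f,g)\text{ and all small }\varepsilon\quad\Longleftrightarrow\quad\min_{S^2}AB>0.
$$
We do not classify the borderline set. It contains both Lindblad's equations and John's equation.

The claim about (1.2) follows from the two theorems when $\lambda\ne0$. For $\lambda=0$, take $f=0$ and $g=\Delta\varphi$, and apply [9] to $v=\varepsilon\varphi+\int_0^tu\,dt$.

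We outline the mechanism when $B=1$. Write $x=r\omega$ and
$$
\alpha=t+r,\qquad\beta=t-r,\qquad\psi=ru,\qquad V=\psi_\beta,\qquad\mathcal L=\alpha\partial_\alpha-\tfrac12A\psi\,\partial_\beta.
$$
Hörmander's asymptotic equation [6] is $\mathcal LV=\frac12\psi V$. It conserves $Ve^{\beta/A}$ along characteristics. If $A>0$, then $V$ can grow only while a characteristic moves outwards, and the boundary of the support limits this motion.

Characteristics that start deep inside the cone could still travel far. To exclude this we must prove that $u<0$ there for all time. The negative sign comes from a source on the cone. The strength of this source may tend to zero, and its angular derivatives may grow without bound. The main work is therefore to prove interior estimates whose leading terms use no angular regularity of the source.

That the interior field is generated on the cone is familiar from [5, 19]. Near the cone we adapt Lindblad's integration along characteristics and his ordering of vector fields [17], together with the weighted energies of [2, 17].

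## 3. Representation formula and bootstrap assumptions

Sections 3–8 prove Theorem 2.1. We may assume $(f,g)\ne0$. We use the standard local existence, finite propagation and continuation theorems [6, Section 6.4].

Since $B$ has no zero, $b$ is timelike. On any fixed time interval, $u$ is $\varepsilon$ times the free solution, up to $O(\varepsilon^2)$ in every $C^k$. We may therefore apply a Lorentz transformation and a time translation, and multiply $u$ by a nonzero constant, to arrange
$$
b=(1,0,0,0),\qquad A>0,
$$
with the solution given near a time $t_0\ge10$ and supported in $\beta\ge1$.

Multiply $u$ by a function of $t$ equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$, and keep the name $u$. Then
$$
\Box u=uu_t+F+f_0,\qquad F=h^{ij}(u)\partial_i\partial_ju+(h^i(u)-b^iu)\partial_iu.\tag{3.1}
$$
Here $f_0=O(\varepsilon)$ in every $C^k$, and $f_0$ is supported in $t_0\le t\le t_0+1$, $\beta\ge1$. Also $\|\partial u(t_0+1)\|_{L^2}\ge c\varepsilon$.

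Let $Z$ denote the translations, rotations, boosts and the scaling field, and put $|w|_k=\sum_{|I|\le k}|Z^Iw|$. We write $\Omega$ for rotations, $\nabla$ for the gradient on $S^2$, and $\dot w=\alpha\partial_\alpha w$. We recall three facts, valid for $\beta\ge1$:

- $|\partial w|_k\lesssim\beta^{-1}|w|_{k+1}$.
- Where $r\simeq t$, $|w|_k$ is equivalent to the norm formed with $\alpha\partial_\alpha$, $\beta\partial_\beta$, $\Omega$. It dominates that norm for all $r>0$.
- Where $\beta\simeq t$, it is equivalent to $\sum_{j\le k}t^j|\partial^jw|$.

Let $\Box^{-1}$ be the forward solution operator, $u^0=\Box^{-1}f_0$, and $\beta_1=2t_0+2$. Then $u^0=0$ for $\beta\ge\beta_1-1$, and $|u^0|_{60}\le C_0\varepsilon/t$.

Fix $N=60$, $n=25$, $\kappa=10^{-3}$ and a sufficiently small absolute constant $\delta>0$. Put $\eta=\sqrt\varepsilon$. In $\mathcal D=\{\beta>0,\ t\le T\}$ we assume
$$
|u|_{N-5}\le4C_0\varepsilon t^{-1+\delta},\tag{3.2}
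$$
$$
|u|+\beta^{3/4}|\partial u|\le\eta t^{-1}.\tag{3.3}
$$
Both hold for $T=t_0+2$, and we shall improve both. Throughout, $\varepsilon$ is small and constants are independent of $\varepsilon$ and $T$. In an exponent $C\delta$, the constant $C$ is absolute. From (3.2),
$$
|F|_{N-7}\lesssim\varepsilon^2t^{-2+3\delta}\beta^{-2}.\tag{3.4}
$$

For $P=(\alpha,\beta,\omega)$ and $0\le\beta'\le\beta\le\alpha'\le\alpha$, set
$$
\zeta=\sin^2\frac\vartheta2=\frac{(\alpha-\alpha')(\beta-\beta')}{(\alpha-\beta)(\alpha'-\beta')},\qquad
\Pi=\frac{\alpha(\alpha'-\beta)(\alpha'-\beta')}{\alpha-\beta'}.
$$
Let $\zeta_0$ be the value of $\zeta$ at $\beta'=0$. Let $M_\zeta q$ be the mean of $q(\alpha',\beta',\cdot)$ over the circle at angle $\vartheta$ from $\omega$. Let $\langle\cdot\rangle$ denote the mean over $\alpha'\in[\beta,\alpha]$. Direct computation gives, with $2r'=\alpha'-\beta'$,
$$
\begin{gathered}
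\zeta\le\beta/\alpha',\qquad|\vartheta_{\beta'}|\le\{2r'(\beta-\beta')\}^{-1/2},\\
0\le\Pi\le\alpha'^2,\qquad|\Pi_{\alpha'}|+|\Pi_{\beta'}|\le3\alpha',\qquad|\Pi_{\alpha'\beta'}|\le\alpha'/(2r').
\end{gathered}\tag{3.5}
$$

**Lemma 3.1.** *Let $q$ be smooth and vanish for $\beta\le1$, and let $w=\Box^{-1}q$. Then*
$$
w(P)=\frac12\Big\langle\int_0^\beta M_\zeta(r'q)\,d\beta'\Big\rangle,\qquad
\alpha(rw)_\alpha(P)=\frac14\Big\langle\int_0^\beta M_\zeta\,\partial_{\alpha'}(\Pi r'q)\,d\beta'\Big\rangle.\tag{3.6}
$$
*Moreover, if $\alpha'^{1/3}\le\beta$ and a function $q(\beta',\omega')$ vanishing for $\beta'\le1$ satisfies $|q|+|\nabla q|\le\beta'^{-2}$, then*
$$
\int_0^\beta M_\zeta q\,d\beta'=M_{\zeta_0}\int_0^{\alpha'^{1/3}}q\,d\beta'+O(\beta^{-1/3}).\tag{3.7}
$$

**Proof.** Write the retarded potential in polar coordinates. As in John's treatment of spherical means [8], replace $\vartheta$ by $t'$ through $(t-t')^2=r^2+r'^2-2rr'\cos\vartheta$. This gives $rw=\frac14\int_\beta^\alpha\int_0^\beta M_\zeta(r'q)\,d\beta'd\alpha'$.

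Differentiate in $\alpha$, use $\zeta_\alpha=-\Pi\zeta_{\alpha'}/(\alpha(\alpha-\beta))$, and integrate by parts in $\alpha'$. The factor $\Pi/(\alpha(\alpha-\beta))$ is $1$ at $\alpha'=\alpha$ and $0$ at $\alpha'=\beta$. Hence the boundary terms cancel, and (3.6) follows.

For (3.7), note that $|\vartheta(\beta')-\vartheta(0)|\lesssim\beta'/\beta$ by (3.5). The error is thus at most $C(\beta^{-1}\log\beta+\alpha'^{-1/3})$. ∎

**Lemma 3.2.** *If $|u|_{k+2}\lesssim\varepsilon t^{-1+d}$ in $\mathcal D$ with a fixed $d\in(0,\delta]$, then $|u-u^0|_k\lesssim\varepsilon^2t^{-1+3d}$.*

**Proof.** We have $|uu_t+F|_k\lesssim\varepsilon^2t^{-2+2d}\beta^{-1}$. Commute with $Z^I$, and use (3.6) and $\langle1/\alpha'\rangle\lesssim\alpha^{-1}\log(2\alpha)$. ∎

## 4. The source on the light cone

For any function $u$,
$$
\psi_{\alpha\beta}-\frac{\Delta_\omega\psi}{4r^2}=\frac r4\Box u.\tag{4.1}
$$
In $\mathcal W=\mathcal D\cap\{\beta\le\sqrt\alpha\}$ we have $\partial_iu=\hat\omega_iV/r+O(|u|_1/t)$ and $\partial_i\partial_ju=\hat\omega_i\hat\omega_jV_\beta/r+O(|u|_2/t)$. Insert these in (4.1), and then integrate in $\beta$. We obtain
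$$
\mathcal LV=\frac12\psi V+R_1,\qquad
\mathcal L\psi=\frac14\psi^2-\frac A2\int_0^\beta V^2d\beta'+R_0,\tag{4.2}
$$
where $R_0=\int_0^\beta R_1d\beta'$ and
$$
|R_1|_{N-7}\lesssim\varepsilon\alpha^{-1+3\delta},\qquad|R_0|_{N-7}\lesssim\varepsilon\alpha^{-1/2+3\delta}.\tag{4.3}
$$
For $\alpha\ge\beta_1$ the only linear part of $R_1$ is $\alpha\Delta_\omega\psi/(4r^2)$. The contribution of $u^0$ to its integral is $\alpha(ru^0)_\alpha$, which vanishes for $\beta\ge\beta_1$. By Lemma 3.2,
$$
|R_0|+|R_1|\lesssim\varepsilon^2\alpha^{-1/3}\qquad\text{for }\beta\ge\beta_1.\tag{4.4}
$$

Define
$$
m_0(\alpha,\omega)=\frac A2\int_0^{\alpha^{1/3}}V^2d\beta,\qquad m=m_0+C_1\varepsilon^2\alpha^{-\kappa}
$$
for $\alpha\ge1/2$ with $\alpha+\alpha^{1/3}\le2T$. Extend $m$ to larger $\alpha$ as a constant in $\alpha$. Let $\bar m(\alpha)$ be its mean over $S^2$. Since $rF/4=A\psi V_\beta/(2\alpha)+O(\varepsilon^2\alpha^{-2+3\delta})$ in $\mathcal W$, with derivatives, an integration by parts gives
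$$
\int_0^{\alpha^{1/3}}(\alpha\partial_\alpha)^k\frac{rF}4\,d\beta=-(\alpha\partial_\alpha)^k\frac{m_0}\alpha+O(\varepsilon^2\alpha^{-5/4}),\qquad k\le n.\tag{4.5}
$$

**Lemma 4.1.** *If $C_1$ is large, then*
$$
|(\alpha\partial_\alpha)^km_0|\lesssim\eta^2\quad(k\le n),\qquad|\dot m|\le2\kappa m,\qquad\bar m(\alpha)\gtrsim\varepsilon^2\alpha^{-C\eta}.
$$

**Proof.** Let $\mathcal P$ be the smallest class of expressions with the following properties. It contains $\psi$ and $V$. It is closed under sums, products, and multiplication by smooth functions of $\omega$. It contains $\int_0^\beta V^2q\,d\beta'$ whenever $q=1$ or $q\in\mathcal P$.

By (3.3), $|V|\lesssim\eta\beta^{-3/4}$, so each $q\in\mathcal P$ is $O(\eta)$. By (3.2), $|q|_n\lesssim\alpha^{C\delta}$. From (4.2),
$$
\mathcal L\int_0^\beta V^2q\,d\beta'=\int_0^\beta V^2\Big\{\mathcal Lq+\Big(\psi-\frac A2V\Big)q\Big\}d\beta'+2\int_0^\beta VR_1q\,d\beta'.
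$$
By induction, $\mathcal L$ maps $\mathcal P$ into itself, modulo terms that are $O(\varepsilon\alpha^{-1/2+C\delta})$ together with $n$ of their $Z$-derivatives.

Along $\beta=\alpha^{1/3}$ we have $\alpha\frac d{d\alpha}=\mathcal L+(\beta/3+A\psi/2)\partial_\beta$. Applied to $\int_0^\beta V^2q$, the last term gives $O(\varepsilon^2\alpha^{-1/3+C\delta})$, with derivatives. Thus, for $1\le k\le n$, there is $q_k\in\mathcal P$ with
$$
(\alpha\partial_\alpha)^km_0=\int_0^{\alpha^{1/3}}V^2q_k\,d\beta+O(\varepsilon^2\alpha^{-1/4})=O(\eta m_0+\varepsilon^2\alpha^{-1/4}).
$$
As $m_0\lesssim\eta^2$, the first two claims follow.

The standard energy identity and (3.3) give $\|\partial u(t)\|_{L^2}^2\gtrsim\varepsilon^2t^{-C\eta}$ for $t\ge t_0+1$. Take $t=\alpha/2$. By (3.2), the region $\beta\ge\alpha^{1/3}$ carries energy $O(\varepsilon^2\alpha^{-1/4})$. In the rest of the slice, $r|\partial u|\lesssim|V(\alpha,\beta,\omega)|+\varepsilon\alpha^{-1+\delta}$. Hence $\|\partial u(\alpha/2)\|_{L^2}^2\lesssim\bar m(\alpha)$. This proves the last claim, which is trivial for bounded $\alpha$. ∎

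## 5. A priori estimate of derivatives inside the cone

Put
$$
\theta=\sqrt{\beta/\alpha},\qquad G=\frac{ru^2}8,\qquad W=\alpha(\psi_\alpha-G).
$$
Since $ruu_t/4=G_\alpha+G_\beta$, equation (4.1) becomes
$$
\frac{W_\beta}\alpha=\frac{\Delta_\omega\psi}{4r^2}+R_2,\qquad R_2=G_\alpha+\frac r4(F+f_0).\tag{5.1}
$$
The next estimate has no growth in time. It measures angular derivatives at the scale $\theta$, and near the cone it involves no $\beta$-derivatives.

**Proposition 5.1.** *In $\mathcal D$, for every fixed $c>0$,*
$$
\begin{aligned}
t^{1+k}|\partial^ku|&\lesssim\eta&&(k\le20,\ \beta\ge c\alpha),\\
\theta^k|(\alpha\partial_\alpha)^j\nabla^kW|&\lesssim\eta&&(j+k\le20,\ \sqrt\alpha\le\beta\le\alpha/4).
\end{aligned}
$$

**Proof.** For $P=(\alpha,\beta,\omega)$ with $1\le\beta\le\alpha$, define the cell
$$
Q(P)=\{\alpha/2\le\alpha'\le2\alpha,\ \ \beta/2\le\beta'\le2\beta,\ \ |\omega'-\omega|\le\theta\}.
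$$
Its space-time volume is $\simeq\alpha^2\beta^2$. Set
$$
[\![w]\!]=\sup_P\frac{\|w\|_{L^2(Q(P)\cap\mathcal D)}}{\alpha\beta\,\varpi},\qquad\varpi=1+\alpha^{1/8}\beta^{-1/4}.
$$
Note that $\varpi\simeq1$ in both regions of the statement.

**Step 1: conformal derivatives.** Let $(x^i)=(t,x)$, $(x_i)=(t,-x)$ and $K_i=2x_ix^j\partial_j-\alpha\beta\partial_i$. We claim that the finite number
$$
\mathcal N_1=\sum_{|I|\le n}[\![\alpha^{1-|I|}K^Iu]\!]
$$
is $O(\eta)$.

Up to sign, the $K_i$ are the coordinate derivatives in the variables $\tilde x=x/(\alpha\beta)$. In these variables $1/\alpha=\tilde t-\tilde r$, $1/\beta=\tilde t+\tilde r$, and $\mathcal D$ is the convex region above a hyperboloid.

Cover the image of $Q(P)\cap\mathcal D$, with bounded overlap, by balls of radius $1/(100\alpha)$ centred in it. Their union is contained in boundedly many cells, apart from a set where $u=0$. The Jacobian is constant on it up to a bounded factor. Each ball meets $\mathcal D$ in a convex set containing a ball of comparable radius. So the rescaled Moser and interpolation inequalities hold uniformly on these sets. With (3.3), they give, for any $\tau>0$,
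$$
\sum_{|I|\le n}[\![\alpha^{2-|I|}K^I(u^2)]\!]\lesssim\eta\mathcal N_1,\qquad
\sum_{|I|<n}[\![\alpha^{1-|I|}K^Iu]\!]\le\tau\mathcal N_1+C_\tau\eta.\tag{5.2}
$$

Put $\mathcal K_i=K_i+2x_i$ and $\widetilde{\mathcal K}_i=K_i+6x_i$, so that $\Box\mathcal K_i=\widetilde{\mathcal K}_i\Box$. Let $|I|=n$. We apply $\mathcal K^I$ to
$$
u=u^0+\Box^{-1}F+\Box^{-1}(uu_t).
$$
Clearly $|\mathcal K^Iu^0|\lesssim\varepsilon\alpha^{n-1}$.

For the second term, (3.4) shows that $q=r\widetilde{\mathcal K}^IF$ satisfies $|q|+|\nabla q|\lesssim\varepsilon^2\alpha^{n-1+3\delta}\beta^{-2}$. In $\mathcal W$, the field $K_i$ equals $\hat\omega_i\alpha^2\partial_\alpha$ plus $\beta$ times a combination of the $Z$. Hence (4.5) and Lemma 4.1 give $\int_0^{\alpha^{1/3}}q\,d\beta=O(\eta^2\alpha^{n-1})$. For $\beta\ge\alpha^{1/3}$, Lemma 3.1 now yields
$$
\alpha^{1-n}|\mathcal K^I\Box^{-1}F|\lesssim\eta^2+\varepsilon^2\alpha^{3\delta}\beta^{-1/3}\lesssim\eta\varpi.
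$$
For $\beta\le\alpha^{1/3}$, the direct bound $\varepsilon^2\alpha^{3\delta}$ from (3.6) is already $O(\eta\varpi)$.

Let $w=\mathcal K^I\Box^{-1}(uu_t)$. Repeated use of the identity
$$
K\partial_jG^j=\partial_j(KG^j-G^k\partial_kK^j)+G^k\partial_k\partial_jK^j,\qquad K=K^j\partial_j,
$$
gives $\Box w=\partial_jG^j+G^4$ with
$$
|G^j|+\alpha|G^4|\lesssim\mathcal G:=\sum_{|J|\le n}\alpha^{n-|J|}|K^J(u^2)|.
$$
Only the causal past of $Q(P)\cap\mathcal D$ matters. Consider the part of this past where $\alpha'\simeq\alpha_*\lesssim\alpha$ and $\beta'\simeq\beta_*\lesssim\beta$, with dyadic $\alpha_*,\beta_*$. By (3.5) its angular radius is $O(\sqrt{\beta/\alpha_*})$, so it is covered by $O(\beta/\beta_*)$ cells. On these cells the weight is at most $C(\beta/\beta_*)^{1/4}\varpi$. By (5.2), the squared $L^2$ norm of $\mathcal G$ on the part with $\alpha'\simeq\alpha_*$ is at most
$$
C(\eta\mathcal N_1\varpi)^2\alpha_*^{2n-2}\sum_{\beta_*}\beta_*^2(\beta/\beta_*)^{3/2}\lesssim(\eta\mathcal N_1\varpi\,\alpha_*^{n-1}\beta)^2.
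$$
Plancherel's theorem gives $\|w(t)\|_{L^2}\lesssim\int_0^t(\sum_j\|G^j\|_{L^2}+t\|G^4\|_{L^2})\,dt'$. Apply it with the sources restricted to the past. We get
$$
\|w\|_{L^2(Q(P)\cap\mathcal D)}\lesssim\alpha^{1/2}\sum_{\alpha_*}\frac\alpha{\alpha_*}\,\alpha_*^{n-1/2}\beta\,\eta\mathcal N_1\varpi\lesssim\alpha^n\beta\,\eta\mathcal N_1\varpi.
$$
The operator $\mathcal K^I-K^I$ has lower order, and (5.2) applies to it. Hence $\mathcal N_1\lesssim(\eta+\tau)\mathcal N_1+C_\tau\eta$, and $\mathcal N_1\lesssim\eta$.

Where $\beta\ge c\alpha$, the fields $K_i/t$ and $t\partial_i$ are equivalent. Sobolev's inequality on the same balls proves the first assertion.

**Step 2: angular derivatives.** Put
$$
\mathcal N_2=\eta+\sum_{|J|=n}[\![\alpha\theta^n\Omega^Ju]\!].
$$
We claim that $\mathcal N_2\lesssim\eta$. By Step 1 we need only consider cells with $\alpha\ge100\beta$.

Since $2\alpha^2\partial_\alpha=K_0-\sum_{i=1}^3\omega_iK_i$, Step 1 controls the pure derivatives $(\alpha\partial_\alpha)^n\psi$. On each cone $\beta=\text{const}$, use interpolation and Moser's inequality on boxes $[\alpha'/2,\alpha']\times\{\text{cap of radius }\sqrt{\beta/\alpha'}\}$. These boxes lie in $\mathcal D$ when their upper ends do. Where $r\simeq t$, we find that all derivatives of $\psi$ of order $\le n$ in $\alpha\partial_\alpha,\theta\Omega$ have norm $O(\mathcal N_2)$. Those with fewer than $n$ rotations have norm $\le\tau\mathcal N_2+C_\tau\eta$. Those of $\psi^2$ have norm $O(\eta\mathcal N_2)$.

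Let $\chi(\beta',\omega')\ge0$ be a cutoff adapted to $Q(P)$, supported in $\beta/4\le\beta'\le4\beta$, $|\omega'-\omega|\le2\theta$. For $|J|=n-1$, put $\phi=\Omega^J\psi$ and $w=\phi_\alpha-\Omega^JG$. By (5.1), $\Delta_\omega\phi=4r^2(w_\beta-\Omega^JR_2)$. Integrating by parts, we obtain
$$
\frac12\frac d{d\alpha'}\iint\chi|\nabla\phi|^2d\beta'd\omega'
\le\iint\big\{\chi\nabla\phi\cdot\nabla\Omega^JG-w\nabla\chi\cdot\nabla\phi+2(\chi r'^2)_{\beta'}w^2+4\chi r'^2w\,\Omega^JR_2\big\}d\beta'd\omega'.\tag{5.3}
$$
The boundary terms at $t=T$ have the favourable sign. This is a form of the $r^2$-weighted estimate of Dafermos and Rodnianski [4].

Consider $\alpha'\simeq\alpha_*\in[10\beta,2\alpha]$. Put $\theta_*=\sqrt{\beta/\alpha_*}$ and $\Xi=\varpi\beta\theta_*^{-n}$. In $L^2(d\alpha'd\beta'd\omega')$ on the support of $\chi$, the preceding bounds and (3.4) give
$$
\begin{aligned}
\|\nabla\phi\|&\lesssim\Xi\mathcal N_2,&\|\nabla\Omega^JG\|&\lesssim\alpha_*^{-1}\Xi\,\eta\mathcal N_2,\\
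\|w\|&\lesssim\alpha_*^{-1}\theta_*\Xi\,(\tau\mathcal N_2+C_\tau\eta),\quad&\|\Omega^JR_2\|&\lesssim(\alpha_*\beta)^{-1}\theta_*\Xi\,\mathcal N_2.
\end{aligned}
$$
So the integral of the right side of (5.3) over this range is at most
$$
C\alpha_*^{-1}\Xi^2(\theta_*/\theta)\,\mathcal N_2(\tau\mathcal N_2+C_\tau\eta).
$$
The dyadic sum is dominated by $\alpha_*\simeq\alpha$. By Step 1, we can start from a value $\alpha'\in[10\beta,20\beta]$ at which $\iint\chi|\nabla\phi|^2\lesssim\beta\eta^2$. Integrating the resulting bound over $[\alpha/2,2\alpha]$ gives $\mathcal N_2^2\lesssim\mathcal N_2(\tau\mathcal N_2+C_\tau\eta)$. This proves the claim.

**Step 3.** By (5.1), both $W$ and $\beta W_\beta$ now have norm $O(\eta)$ where $\beta\le\alpha/2$, together with $n-2$ derivatives in $\alpha\partial_\alpha,\theta\Omega$. On $[\alpha/2,\alpha]\times[\beta/2,\beta]\times\{\text{cap}\}$, apply Sobolev's inequality first in $\beta$ and then in the other three variables. This proves the second assertion. ∎

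## 6. Negativity inside the cone

We first construct a comparison function. For $\beta\ge1$, put $s=\beta/\alpha$ and
$$
\mu_0(P)=\langle M_{\zeta_0}m\rangle=\int_{S^2}\frac s{d^2}\,m\Big(\frac\beta d,\omega'\Big)\frac{d\omega'}{4\pi},\qquad d=s+(1-s)z,\quad z=\frac{|\omega-\omega'|^2}4.
$$
The second form follows from $\beta/\alpha'=s+(1-s)\zeta_0$. On each outgoing ray, define
$$
\dot\mu=\tfrac14(\mu_0-\mu),\qquad\dot\Phi=\mu-\Phi^2,\qquad\mu=\Phi=\bar m(\beta)\ \text{ at }\alpha=\beta.\tag{6.1}
$$
Put $\nu=\mu+\Phi^2$.

**Lemma 6.1.**

(a) *The functions $\mu$ and $\Phi$ vary by bounded factors on each cell. Where $s\simeq1$, we have $\mu_0\simeq\mu\simeq\Phi\simeq\bar m(\beta)$. Everywhere,*
$$
\varepsilon^2\alpha^{-\kappa}\lesssim\mu_0\lesssim\mu\lesssim\Phi\le(\sup m)^{1/2},\qquad\nu\lesssim\eta^2,\qquad\Phi\gtrsim\varepsilon^2\alpha^{-C\eta}.
$$

(b) *The function $\alpha^{1/4}\nu$ is nondecreasing in $\alpha$, and $\theta\Phi^2\lesssim\eta\nu$.*

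(c) *For $1\le\beta'\le\beta$, we have $\langle M_\zeta\nu\rangle\lesssim(\beta/\beta')^{1/4}\nu(P)$.*

**Proof.** Solve the first equation of (6.1). Since $d\simeq s+z$ and $|\dot m|\le2\kappa m$, we get
$$
\mu\simeq\int_{S^2}\frac{s^{1/4}}{(s+z)^{5/4}}\,m\Big(\frac\beta{s+z},\omega'\Big)d\omega'.\tag{6.2}
$$
This gives the statements on $\mu_0$ and $\mu$ in (a). Also $\mu\le\sup m\lesssim\eta^2$, so $\Phi\le(\sup m)^{1/2}$. Then $\dot\Phi\ge\mu-C\eta\Phi$, which with Lemma 4.1 gives both lower bounds for $\Phi$.

By (6.1), $\alpha^{1/4}\mu$ and $\alpha^{1/4}\Phi^2$ are nondecreasing. Integrating $\dot\Phi\le\mu$ gives $\Phi\lesssim s^{-1/4}\mu$. This proves (b).

Now use $(s,\beta,\omega)$ as variables. Let $L=\beta/\beta'\ge1$ and $|\omega'-\omega|\lesssim\sqrt s$. By (6.2),
$$
\mu(s_1,\beta',\omega')\le CL^{2\kappa}\mu(s_1,\beta,\omega)\qquad(s\le s_1\le1),
$$
and the same holds with the two points exchanged. If $\mu$ and the initial value are multiplied by a constant $\ge1$, the same multiple of $\Phi$ is a supersolution of the new equation. Thus these inequalities also hold for $\Phi$. Together with $|\dot\Phi|\lesssim\Phi$, this completes (a). It also gives
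$$
\Phi(s/L,\beta',\omega')\le CL^{2\kappa}\Phi(P)+\Sigma(\omega'),\qquad\Sigma=\int_{s/L}^s\mu(s_1,\beta',\omega')\frac{ds_1}{s_1}.
$$

Let $\operatorname{Av}$ be the mean over $|\omega'-\omega|\le2\sqrt s$. For $s/L\le s_1\le s$, the kernel in (6.2) at scale $s_1$ has bounded integral, and its mean is dominated by the kernel at scale $s$. The two arguments of $m$ have ratio between $c/L$ and $C$. Hence $\operatorname{Av}\mu(s_1,\beta',\cdot)\lesssim L^{2\kappa}\mu(P)$. Since $\Sigma\lesssim\eta^2\log L$, it follows that $\operatorname{Av}\Sigma^2\lesssim L^{2\kappa}(\log L)^2\mu(P)$. Returning to the original variables,
$$
\operatorname{Av}\nu(\alpha,\beta',\cdot)\lesssim L^{1/4}\nu(\alpha,\beta,\omega).\tag{6.3}
$$

If $L\le2$, then (c) follows from (a), (b) and $\zeta\le\beta/\alpha'$. If $L\ge2$, then
$$
\frac{d\alpha'}{\alpha-\beta}\simeq\frac{\alpha'}\alpha\,\frac{|d\zeta|}{\beta/\alpha'}.
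$$
The measure $d\zeta$ is the normalized area on $S^2$. By (a) and (6.3), the range $\alpha_*\le\alpha'\le2\alpha_*$ therefore contributes at most $C(\alpha_*/\alpha)L^{1/4}\nu(\alpha_*,\beta,\omega)$. Summing with (b) proves (c). ∎

Let $\mathcal I=\mathcal D\cap\{\beta\ge\sqrt\alpha,\ \beta\ge\beta_1\}$.

**Proposition 6.2.** *There is $\beta_0\ge\beta_1$, independent of $\varepsilon$ and $T$, such that*
$$
-tu\simeq\Phi\qquad\text{in }\mathcal I\cap\{\beta\ge\beta_0\}.
$$

**Proof.** We use a second continuity argument. Assume
$$
|W|\le\Lambda\nu,\qquad t|u|\le\Lambda\Phi\qquad\text{in }\mathcal I\cap\{t\le T'\},\tag{6.4}
$$
with $\Lambda=\eta^{-1/20}$ and $T'\le T$. On any fixed bounded part of $\mathcal I$, Lemmas 3.2 and 6.1 give (6.4) with a constant in place of $\Lambda$. We prove the same for $\beta\ge\beta_0$.

**Step 1: the error density.** Put
$$
\Gamma=\theta\alpha^2\big\{|G_\alpha|+\alpha|G_{\alpha\alpha}|+r^{-1}(|G|+|\nabla G|+\alpha|\nabla G_\alpha|)\big\}.
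$$
We claim that
$$
\Gamma\lesssim\eta^{3/5}\nu+\varepsilon^2\alpha^{-1/5}\qquad(\beta\ge1,\ t\le T').\tag{6.5}
$$
Everywhere, $\Gamma\lesssim\theta t^2|u|_2^2\lesssim\varepsilon^2\theta\alpha^{2\delta}$. So we need only consider points of $\mathcal I$ with $t$ large.

If $\alpha\le8\beta$, interpolate between (6.4) and Proposition 5.1 on a backward cone of height $t/100$. There $\Phi\simeq\nu$, so $t^{1+k}|\partial^ku|\lesssim\Lambda\nu^{9/10}$ for $k\le2$. Hence $\Gamma\lesssim\Lambda^2\nu^{9/5}$.

If $\alpha\ge8\beta$, interpolation on $[\alpha/2,\alpha]\times\{\text{cap of radius }\theta\}$ gives
$$
|\dot W|+\theta|\nabla W|\lesssim\Lambda\nu^{9/10}.
$$
From $\dot\psi=W+\alpha\psi^2/(8r)$ we get $\nabla\dot\psi=\nabla W+O(\eta)\nabla\psi$. Integrate this from $\alpha=8\beta$. By Lemma 6.1(b), the value of $\theta^{-1}\nu^{9/10}$ at $\alpha'\le\alpha$ is at most $(\alpha'/\alpha)^{1/4}$ times its value at $\alpha$. Thus $\theta|\nabla\psi|\lesssim\Lambda\nu^{9/10}$. The equation for $\dot\psi$ then gives
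$$
|\dot\psi|+|\ddot\psi|+\theta|\nabla\psi|+\theta|\nabla\dot\psi|\lesssim\Lambda^2\nu^{9/10}.
$$
As $|\psi|\le\Lambda\Phi\le\Lambda\nu^{1/2}$, we find $\Gamma\lesssim\Lambda^4(\theta\Phi^2+\nu^{7/5})\lesssim\Lambda^4\eta^{4/5}\nu$. This proves (6.5).

**Step 2: a Riccati equation.** Let $P\in\mathcal I$ with $t\le T'$. We compute $\dot\psi(P)$ by (3.6). There is no contribution from $u^0$.

For the source $ruu_t/4=G_\alpha+G_\beta$, integrate by parts in $\beta'$. The boundary term at $\beta'=\beta$, where $\zeta=0$, is $\langle\partial_{\alpha'}(\Pi G)\rangle=\alpha G(P)$. The remainder is
$$
\Big\langle\int_0^\beta\big\{M_\zeta\,\partial_{\alpha'}(\Pi G_\alpha-\Pi_{\beta'}G)-(\partial_{\beta'}M_\zeta)\,\partial_{\alpha'}(\Pi G)\big\}d\beta'\Big\rangle.
$$
We have $|(\partial_{\beta'}M_\zeta)q|\le|\vartheta_{\beta'}|\,M_\zeta|\nabla q|$. By (3.5), (6.5) and Lemma 6.1(c), the remainder is bounded by
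$$
C\int_1^\beta\frac{\langle M_\zeta\Gamma\rangle}{\sqrt{\beta'(\beta-\beta')}}\,d\beta'\lesssim\eta^{3/5}\nu(P)+\varepsilon^2\alpha^{-1/5}.
$$

For the source $F$, put $q=\partial_{\alpha'}(\Pi r'F/4)$. Then $|q|+|\nabla q|\lesssim\varepsilon^2\alpha'^{3\delta}\beta'^{-2}$. At $\beta'=0$ we have $\Pi=\alpha'(\alpha'-\beta)$, so (3.5) and (4.5) give
$$
\int_0^{\alpha'^{1/3}}q\,d\beta'=-\partial_{\alpha'}\{(\alpha'-\beta)m\}+O(\varepsilon^2\alpha'^{-\kappa}).
$$
By Lemma 4.1, the derivative on the right lies between $m/2$ and $2m$. Now apply (3.7). With $\Psi=-\psi$, we conclude that
$$
-W=\dot\Psi+\frac\alpha{8r}\Psi^2=\tilde\mu+O(\eta^{3/5}\nu+\varepsilon^2\alpha^{-\kappa}),\qquad\tfrac12\mu_0\le\tilde\mu\le2\mu_0.\tag{6.6}
$$
In particular, $|W|\lesssim\nu$. No constant so far depends on $\beta_0$.

**Step 3: comparison.** Let $\beta\ge\beta_0$, with $\beta_0$ large. For $\alpha\le2\beta$, the quadratic term in (6.6) is $O(\Lambda^2\eta\Phi)$. By Lemma 4.1, the errors are also small compared with $\bar m(\beta)$. Hence $\dot\Psi\simeq\bar m(\beta)$. Since $\Psi=0$ at $r=0$, we get $-tu\simeq\Phi$ in this range.

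For $\alpha\ge2\beta$, we have $\frac14\le\alpha/(8r)\le\frac12$. For large $C_2$, the function $C_2\Phi$ is a supersolution of (6.6), because
$$
C_2\dot\Phi+\tfrac14C_2^2\Phi^2\ge C_2\nu.
$$
For a subsolution, take
$$
\underline\Psi=c_1(1+s^{\kappa/2})(\Phi+8\mu).
$$
By (6.1), $\dot\Phi+8\dot\mu=2\mu_0-\nu$. So for small $c_1>0$,
$$
\alpha\partial_\alpha\underline\Psi+\tfrac12\underline\Psi^2\le\tfrac12\mu_0-\tfrac12c_1\nu-\tfrac12c_1\kappa s^{\kappa/2}\Phi.
$$
Since $s^{\kappa/2}\Phi\gtrsim\beta_0^{\kappa/2}\varepsilon^2\alpha^{-\kappa}$, the last two terms dominate the errors in (6.6) once $\beta_0$ is large. We choose $c_1$ and $C_2$ so that also $\underline\Psi\le\Psi\le C_2\Phi$ at $\alpha=2\beta$. These inequalities then persist. This improves (6.4) and proves the proposition. ∎

## 7. Sharp estimates near the cone

Put $\alpha_0=\beta_0^2$. The estimates of this section follow from (3.2) for bounded $\alpha$, so we work in $\mathcal W\cap\{\alpha\ge\alpha_0,\ \beta\ge1\}$.

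Since $|\mathcal L\beta|\lesssim\eta$, each integral curve of $\mathcal L$ enters this region through $\alpha=\alpha_0$ or $\beta=\sqrt\alpha$, and stays in it until $t=T$. Let $\rho$ be the value of $\beta$ at entry. Let $\mathcal W_0$ be the part where $\rho\le\beta_0$. Define
$$
p=\psi+AV,\qquad Y=p_\beta,\qquad E=\exp\int\frac\psi2\frac{d\alpha}\alpha=e^{-(\beta-\rho)/A},\qquad\sigma=\exp\int\frac p2\frac{d\alpha}\alpha.
$$
The integrals are taken along the curve from its entry point. Differentiating (4.2) gives
$$
\mathcal LY=\tfrac12pY+O(\varepsilon\alpha^{-1+3\delta}).\tag{7.1}
$$
Finally, put $H_u=(h^{ij})'(u)\partial_i\partial_ju+(h^i)'(u)\partial_iu$.

**Lemma 7.1.** *If $\beta_0$ is a sufficiently large constant, then in $\mathcal D$*
$$
|u|+\beta^{3/4}|\partial u|\lesssim\frac\varepsilon t,\qquad
|H_u|\lesssim\frac\varepsilon t\times\begin{cases}\sigma&\text{in }\mathcal W_0,\\ \beta^{-3/4}&\text{elsewhere.}\end{cases}\tag{7.2}
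$$

**Proof.** Let $\rho\ge\beta_0$, and let $q$ be $\psi$ or $\psi+2AV$. At entry, Lemma 3.2 gives $|V|\lesssim\varepsilon^2\rho^{-1+6\delta}$. Proposition 6.2 then gives $q\le-c\varepsilon^2\rho^{-C\eta}$ there. As long as $\beta\ge\beta_1$, (4.2) and (4.4) imply
$$
\mathcal Lq\le\tfrac12\psi q+C\varepsilon^2\alpha^{-1/3}.
$$
Since $E^{-1}\le\alpha^{C\eta}$, we get $q/E\le-c\varepsilon^2\rho^{-C\eta}+C\varepsilon^2\rho^{-1/2}<0$. In particular $\psi<0$, so $\beta$ increases and the argument continues up to $t=T$. Therefore
$$
\beta\ge\rho,\qquad p\le\psi/2,\qquad\sigma\le E^{1/2}\qquad\text{for }\rho\ge\beta_0.
$$
We now fix $\beta_0$. On every curve $\beta\ge\rho-\beta_0$. As $A>0$, this gives
$$
\rho^{-d}E^{1/2}\lesssim\beta^{-d}\qquad(0\le d\le2).\tag{7.3}
$$
Integrating (4.2) and (7.1), with entry values from (3.2), we obtain
$$
|V|\lesssim\varepsilon\rho^{-3/4}E,\qquad|Y|\lesssim\varepsilon\rho^{-3/4}\sigma.\tag{7.4}
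$$
Hence $|V|\lesssim\varepsilon\beta^{-3/4}$, $m\lesssim\varepsilon^2$ and $\Phi\lesssim\varepsilon$. By Proposition 6.2, $t|u|\lesssim\varepsilon$ in $\mathcal I$.

On curves with $\rho\ge\beta_0$ this bound persists, because $\Psi>0$ and $\mathcal L\Psi\le C\varepsilon^2-\Psi^2/4$. In $\mathcal W_0$ it follows by integrating $|V|\lesssim\varepsilon e^{-\beta/A}$.

In $\mathcal W$ we have $H_u=Y/r+O(\varepsilon t^{-2+2\delta})$ and $\sigma\ge\alpha^{-C\varepsilon}$. Outside $\mathcal W$, the bounds for $\partial u$ and $H_u$ follow from (3.2). This proves (7.2). ∎

Thus (3.3) is improved. The factor $\sigma$ may grow, and we compensate for it by a weight, as in [2, 17].

In $\mathcal W_0$ we have $\mathcal L\rho_\beta=\frac12AV\rho_\beta$, so $\sigma=\rho_\beta E$. By (7.4), in the variables $(\alpha,\rho,\omega)$,
$$
\partial_\rho\log\sigma=\frac12\int\frac Y{\rho_\beta}\frac{d\alpha}\alpha=O\big(\varepsilon\log(\alpha/\alpha_0)\big).
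$$
Set $\Theta=(\alpha/\alpha_0)^{C_3\varepsilon(\beta_0-\rho)}$ in $\mathcal W_0$, and $\Theta=1$ elsewhere. Then $1\le\Theta\le\alpha^{C\varepsilon}$ and $\mathcal L\log\Theta=O(\varepsilon)$. If $C_3$ is large, then on each segment of $\mathcal W_0$ with $\alpha,\omega$ fixed,
$$
\Theta\text{ and }\sigma\Theta\text{ are nonincreasing in }\beta,\qquad\int\sigma\,d\beta=\int E\,d\rho\lesssim1.\tag{7.5}
$$

**Lemma 7.2.** *With $\gamma=10^{-4}$, we have $|u|_{33}\lesssim\varepsilon t^{-1+C\varepsilon}\beta^\gamma$ in $\mathcal D$.*

**Proof.** Outside $\mathcal W$ this follows from (3.2). In $\mathcal W$, use words $X^I$ of length $\le33$ in $\partial_\beta,\alpha\partial_\alpha,\beta\partial_\beta,\Omega$. Give $\partial_\beta$ weight one and the other fields weight two, and let $\|I\|$ be the total weight. Put $\gamma_l=2^{l+1}\delta$ and
$$
a_l(\alpha)=\sup_{\beta,\omega}\sum_{\|I\|\le l}\rho^{-\gamma_l}\big(|X^I\psi|+\Theta\rho^{1/2}|X^IV|\big).
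$$
We take $\delta$ so small that $\gamma_{66}\le\gamma$. The entry values are $O(\varepsilon)$ by (3.2), and $a_0\lesssim\varepsilon\alpha^{C\varepsilon}$.

Apply $X^I$ to (4.2), with $1\le\|I\|\le l$. The commutator with $A\psi\partial_\beta$ consists of terms $X^J\psi\,\partial_\beta X^K$ with $|K|<|I|$ and $\|J\|+\|K\|\le l$. The word $\partial_\beta X^K$ can have weight $l$ only if $X^J\psi$ is $\psi$ or $V$, and these are $O(\varepsilon)$. Hence, apart from the errors (4.3),
$$
\begin{aligned}
|\mathcal LX^IV|&\lesssim|Y||X^I\psi|+\varepsilon\sum_{\|K\|\le l}|X^KV|+\rho^{\gamma_l-1/2}a_{l-1}^2,\\
|\mathcal LX^I\psi|&\lesssim\sum_{\|K\|\le l}\Big(\varepsilon|X^K\psi|+\int_1^\beta|V||X^KV|\,d\beta'\Big)+\alpha^{C\varepsilon}\rho^{\gamma_l}a_{l-1}^2.
\end{aligned}
$$
For the last term we used $\rho\lesssim\beta\le\rho\alpha^{C\varepsilon}$.

The integral is $O(\varepsilon a_l)$ by (7.3) and (7.4). Outside $\mathcal W_0$ we have $\Theta\rho^{1/2}|Y|\lesssim\varepsilon$. In $\mathcal W_0$, (7.5) gives
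$$
\Theta|Y||X^I\psi|\lesssim\varepsilon a_l\,\sigma\Theta\int_1^\beta\Theta^{-1}d\beta'\le\varepsilon a_l\int_1^\beta\sigma\,d\beta'\lesssim\varepsilon a_l.
$$
Therefore
$$
a_l(\alpha)\lesssim\varepsilon+\int_{\alpha_0}^\alpha\big(\varepsilon a_l+\alpha'^{C\varepsilon}a_{l-1}^2\big)\frac{d\alpha'}{\alpha'}.
$$
Gronwall's inequality and induction give $a_l\lesssim\varepsilon\alpha^{C\varepsilon}$. ∎

## 8. Energy estimates and global existence

For words $Z^I$ of length $\le N$, give translations weight one and the other fields weight two. Norms in this section are in $L^2(\mathbf R^3)$. Put $d=\frac12+\frac\delta8$. For $0\le l\le2N$, define
$$
e_l=\sum_{\|I\|\le l}\big(|\partial Z^Iu|+\beta^{-1}|Z^Iu|\big),
$$
$$
\mathcal E_l(t)=\sup_{t'\le t}\Big\{\sum_{\|I\|\le l}\|\Theta^{1/2}\beta^{-\gamma l}\partial Z^Iu(t')\|+\big\|\beta^{-d}|u|_{[l/2]}(t')\big\|\Big\},
$$
with $e_{-1}=\mathcal E_{-1}=0$. We shall prove
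$$
\mathcal E_l(t)\lesssim\varepsilon+\varepsilon\mathcal E_l(t)+\varepsilon\int_{t_0}^t\big(\mathcal E_l+t'^{C\varepsilon}\mathcal E_{l-1}\big)\frac{dt'}{t'}.\tag{8.1}
$$

**Step 1: weighted inequalities.** Let $w$ vanish for $\beta\le1$, and write $\|w\|_l=\|\Theta^{1/2}\beta^{-\gamma l}w\|$.

Consider a ray with $t,\omega$ fixed. On its part in $\mathcal W_0$, we have $-\partial_r\rho\simeq\rho_\beta$, and $\alpha$ varies by at most a factor two. Also $\mathcal L\log\sigma$ and $\mathcal L\log\Theta$ are $O(\varepsilon)$. So (7.5) holds on this ray up to constant factors. With $\varrho=\Theta\beta^{-2\gamma l}r^2$, we get in $\mathcal W_0$
$$
\sigma\varrho w^2\lesssim\int_r^{t-1}\sigma\varrho|w||w_r|\,dr'.
$$
Multiply by $\sigma$ and integrate. Together with the usual Hardy inequality for a monotone weight, this gives
$$
\|1_{\mathcal W_0}\sigma w\|_l+\|\beta^{-1}w\|_l\lesssim\|\partial w\|_l.\tag{8.2}
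$$

Write $\Box_{\mathbf g}=\mathbf g^{ij}\partial_i\partial_j=\Box-h^{ij}(u)\partial_i\partial_j$. The energy current
$$
\mathcal J^i=\mathbf g^{ij}\partial_jw\,w_t-\tfrac12\delta_0^i\,\mathbf g(dw,dw)\tag{8.3}
$$
satisfies $\partial_i\mathcal J^i=w_t\Box_{\mathbf g}w+O(|\partial u||\partial w|^2)$. It is nonnegative on future causal covectors.

By (7.2), $d\beta+C\varepsilon t^{-1}dt$ is future causal. In $\mathcal W_0$ we have $\beta\lesssim\log t$ and $t^{-C\varepsilon}\le\rho_\beta\le t^{C\varepsilon}$. Differentiating $\mathcal L\rho=0$ in $\omega$ gives $|\nabla\rho|\lesssim t^{2\delta}$. Hence
$$
\mathbf g(d\rho,d\rho)=4\rho_\alpha\rho_\beta-Au\rho_\beta^2+O(t^{-2+5\delta})=O(t^{-2+5\delta}),\qquad\mathbf g(d\rho,dt)\ge\rho_\beta/2.
$$
So $d\rho+Ct^{-3/2}dt$ is also future causal. It follows that $\mathcal J^i\partial_i\log(\Theta\beta^{-2\gamma l})\le C\varepsilon t^{-1}|\partial w|^2$. Thus, for $w$ vanishing for $t\le t_0$,
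$$
\|\partial w(t)\|_l\lesssim\int_{t_0}^t\Big(\frac\varepsilon{t'}\|\partial w\|_l+\|\Box_{\mathbf g}w\|_l\Big)dt'.\tag{8.4}
$$

**Step 2: the differentiated part of $\mathcal E_l$.** Commute (3.1) with $Z^I$, $\|I\|\le l$. Apart from $H_uZ^Iu$ and derivatives of $f_0$, the function $\Box_{\mathbf g}Z^Iu$ is a sum of products
$$
O(1)\,Z^{J_1}u\cdots Z^{J_j}u\,\partial Z^Ku,\qquad j\ge1.
$$
As in Lemma 7.2, if $K$ has weight $l$, then its coefficient is $O(|u|+|\partial u|)$. In all other products every word has weight less than $l$, and Lemma 7.2 applies to all factors but one. Thus
$$
|\Box_{\mathbf g}Z^Iu|\lesssim|H_u||Z^Iu|+\frac\varepsilon t\big(e_l+t^{C\varepsilon}\beta^\gamma e_{l-1}\big)+|f_0|_N.
$$
In $\mathcal W_0$ we estimate the first term by (7.2) and (8.2). Elsewhere we use (7.2), $\Theta=1$, and
$$
|Z^Iu|\lesssim|u|_{[l/2]}+e_{l-1}.
$$
This holds because a word either has no translation, or has one that can be commuted to the left. Now (8.4) bounds the first part of $\mathcal E_l$ by the right side of (8.1).

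**Step 3: the undifferentiated part.** For sources supported in $\beta\ge1$,
$$
\|\beta^{-d}\Box^{-1}(\partial_iG^i+G^4)(t)\|\lesssim\int_0^t\Big(\sum_i\|\beta^{-d}G^i\|+\|\beta^dG^4\|\Big)dt'.\tag{8.5}
$$
For the divergence term, write the equation as the symmetric system
$$
w_t=\operatorname{div}\mathbf p+G^0,\qquad\mathbf p_t=\nabla_xw+(G^1,G^2,G^3),
$$
and use the energy $\int\beta^{-2d}(w^2+|\mathbf p|^2)\,dx$. The derivative of the weight has the favourable sign. For $G^4$, use that $M_\zeta$ is a contraction on $L^2(S^2)$. By (3.6) and Schwarz's inequality, $\|r\Box^{-1}G^4\|_{L^2(S^2)}\lesssim\int_0^t\|\beta^dG^4\|\,dt'$. Since $2d>1$, (8.5) follows.

The nonlinear term has the form
$$
uu_t+F=\tfrac12\partial_t(u^2)+\partial_i\big(h^{ij}(u)\partial_ju+O(u^3)\big)-(h^{ij})'(u)\,\partial_iu\,\partial_ju,
$$
where $O(u^3)$ stands for smooth functions of $u$. For $|I|\le k=[l/2]$, Lemmas 7.1 and 7.2 therefore give $\Box Z^I(u-u^0)=\partial_iG^i+G^4$ with
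$$
|G^i|\lesssim|u^2|_k+\frac\varepsilon t\big(|u|_k+e_l+t^{C\varepsilon}\beta^\gamma e_{l-1}\big),\qquad
|G^4|\lesssim\frac\varepsilon t\beta^{-3/4}\big(e_l+t^{C\varepsilon}e_{l-1}\big).
$$
Since $d+\gamma l<3/4$, all terms except $|u^2|_k$ contribute at most the right side of (8.1).

For that term, divide a slab $t_1/2\le t\le t_1$ into the block $r\le t/2$ and dyadic blocks in $\beta$. After rescaling, each block is a fixed domain on which $|\cdot|_k$ is equivalent to the ordinary derivatives of order $\le k$. Moser's inequality and (7.2) give
$$
\int_{t_1/2}^{t_1}\big\|\beta^{-d}|u^2|_k\big\|\,dt\lesssim\varepsilon\mathcal E_l(t_1).
$$
Sum over $t_1=2^{-j}t$ and use the monotonicity of $\mathcal E_l$. This completes the proof of (8.1).

**End of the proof of Theorem 2.1.** By (8.1) and induction, $\mathcal E_l\lesssim\varepsilon t^{C\varepsilon}$ for all $l\le2N$. Sobolev's inequality on the same blocks gives
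$$
|u|_{N-3}\lesssim t^{-1}\beta^{\delta/8}\mathcal E_{2N}\lesssim\varepsilon t^{-1+\delta/4}.
$$
By Lemma 3.2,
$$
|u|_{N-5}\le C_0\varepsilon t^{-1}+C\varepsilon^2t^{-1+3\delta/4}\le2C_0\varepsilon t^{-1+\delta}.
$$
This improves (3.2), and Lemma 7.1 improved (3.3). The smallness required of $\varepsilon$ does not depend on $T$. Hence the estimates hold throughout the interval of existence, and the solution is global. The decay estimate is (7.2), and the sign statement follows from Proposition 6.2. Both carry over to the original coordinates. ∎

## 9. Upper bound of the lifespan

We prove Theorem 2.2. We combine an exponential test function, as in Yordanov and Zhang [21], with an energy weight in the spirit of Alinhac [1].

Write $A$, $B$, $\hat\omega$ for the values at $\omega_0$, and $\lambda=\lambda_0$. Replacing $u$ by $-u$ if necessary, we assume $B>0>A$. Put
$$
\varphi=e^{\lambda(x\cdot\omega_0-t)},\qquad\bar\partial u=\nabla_xu+\omega_0u_t,
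$$
$$
\mathcal Q^i=\mathbf g^{ij}(u)\partial_ju+\int_0^u\big(\lambda\,\mathbf g^{ij}(v)\hat\omega_j-h^i(v)\big)dv.
$$
As long as $|u|+|\partial u|\le\eta_0$, the equation gives
$$
\varphi^{-1}\partial_i(\varphi\mathcal Q^i)=-a^{ij}\partial_iu\,\partial_ju+\tfrac12(\lambda B+\lambda^2A)u^2+O\big(\eta_0(u^2+|\partial u|^2)\big).
$$
Here $\lambda B+\lambda^2A=\lambda B/2>0$. Since $\partial u=\hat\omega u_t+(0,\bar\partial u)$ and $A<0$,
$$
-a^{ij}\partial_iu\,\partial_ju\ge c|\partial u|^2-C|\bar\partial u|^2.
$$
The current (8.3), with $w=u$, satisfies
$$
\varphi^{-1}\partial_i(\varphi\mathcal J^i)=-\tfrac12\lambda|\bar\partial u|^2+O(\eta_0|\partial u|^2).
$$
Choose $C_4$ large, and then $\eta_0$ small. The function $I(t)=\int\varphi(\mathcal Q^0-C_4\mathcal J^0)\,dx$ then satisfies
$$
I'(t)\ge c\int\varphi(u^2+|\partial u|^2)\,dx,\qquad|I(t)|\lesssim\int\varphi(|u|+|\partial u|)\,dx.
$$
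The solution is supported in $|x|\le t+R$ for some $R$, and $\int_{|x|\le t+R}\varphi\,dx\lesssim1+t$. Schwarz's inequality yields
$$
I'\ge\frac{cI^2}{1+t}.
$$
By assumption,
$$
I(0)=\varepsilon\int e^{\lambda x\cdot\omega_0}(g+\lambda f)\,dx+O(\varepsilon^2)\ge c\varepsilon.
$$
Integration gives $\log(1+T(\varepsilon))\le C/\varepsilon$. ∎
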